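\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

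\title{Crystalline representations of geometric origin\\
with arbitrary Hodge type and monodromy group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a subquotient of a tensor product of Tate modules of hyperelliptic
Jacobians over a $p$-adic field. We prove that every sufficiently small
deformation of the Hodge filtration of $V$, horizontal or not, defines a
subquotient of the cohomology of a smooth projective variety.
We deduce that, for every reductive group split by an unramified extension
and every Hodge cocharacter, representations of geometric origin fill a
non-empty open subset of a basic period domain. In particular, every split
simple adjoint group occurs, with every non-trivial Hodge cocharacter, as the
monodromy group of a crystalline representation of geometric origin.
\end{abstract}

\tableofcontents

\section{Introduction}

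Let $K$ be a finite extension of $\Qp$ and $G_K$ its absolute Galois group.
Crystalline representations of $G_K$ are classified by weakly admissible
filtered modules \cite{CF}. Their lattices are classified by Kisin modules with
additional structures; see \cite{Kis}, \cite{Li}, \cite{BS}, and \cite{CL},
\cite{Oz} for general lifts of Frobenius. In height one these linear data have a
geometric meaning, since they describe $p$-divisible groups and their
Dieudonn\'e crystals. This paper concerns their geometric meaning in arbitrary
height.

We say that a $\Qp$-representation of $G_K$ is {\it geometric} if it is a
subquotient of a finite direct sum of representations
$H^i(Z_{\overline{K}},\Qp)(j)$, with $Z$ smooth and projective over $K$.
The Frobenius eigenvalues of a geometric representation are Weil numbers
(cf.\ \cite[II.5]{Ber}), which leaves countably many possibilities for them.
The continuous parameter is the Hodge filtration. Thus the local analogue of the
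Fontaine--Mazur problem is the following.

\begin{question}
\label{Q}
For a fixed $\varphi$-module, which filtrations define geometric
representations?
\end{question}

For weights in $[0,1]$ one can use Honda--Tate theory and the deformation theory
of abelian varieties, as Volkov did over $\Qp$ \cite{Vo}. Tensor constructions
from abelian varieties only give Hodge cocharacters with weights $-1,0,1$ on the
Lie algebra of the monodromy group. For other cocharacters, automorphic forms
provide countably many examples, while the period maps of algebraic families are
restricted by Griffiths transversality. Over $\mathbb{C}$, this restriction
implies that almost no Hodge structure of such a type comes from geometry
(\cite[p.~300]{Gr}; see also \cite{Kr}). We show that over $K$ there is no such
obstruction, whatever the group and the Hodge type.

\begin{theorem}[= Theorem \ref{MT}]
Let $C_1,\dots,C_n$ be hyperelliptic curves over $K$, with arbitrary reduction,
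and let $V$ be a subquotient of $H^1(C_1)\otimes\cdots\otimes H^1(C_n)$.
Then every filtration on $D_{\dR}(V)$ which is sufficiently close to the Hodge
filtration is weakly admissible and defines a geometric representation.
\end{theorem}

\noindent
Elliptic curves are included, and there is no assumption on $p$ or $K$.
We apply this to the period domains of Rapoport and Zink \cite{RZ}.

\begin{theorem}[= Theorem \ref{PD} and Remark \ref{cases}]
Let $G$ be a connected reductive group over $\Qp$ which splits over an
unramified extension, $\mu$ any geometric conjugacy class of cocharacters, and
$\cF$ the flag variety of $\mu$. There exist $K$ and a basic element
$b\in G(K_0)$ such that, for every finite extension $K'/K$, the geometric points
of the period domain of $(G,b,\mu)$ contain a non-empty open subset of
$\cF(K')$.
\end{theorem}

\noindent
For a split group, if coefficients are allowed, one may prescribe any Newton
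point which satisfies Mazur's inequality (Remark \ref{cases}).

\begin{corollary}[= Corollary \ref{mono}]
Let $G$ be a split simple adjoint group and $\mu$ any non-trivial cocharacter.
Over a suitable $K$, there is a geometric crystalline representation with Hodge
cocharacter $\mu$ whose algebraic monodromy group is $G$ over
$\overline{\mathbb{Q}}_p$.
\end{corollary}

\noindent
This applies, for example, to $E_8$ with any Hodge type and to the minuscule
types of $E_6$ and $E_7$. Over number fields, motives with exceptional Galois
groups were constructed for particular Hodge types by Yun \cite{Yu}.

We do not answer Question \ref{Q} completely. The size of our neighbourhoods is
not controlled, and their centres have to come from hyperelliptic curves.
We obtain subquotients, and we claim neither that they are direct summands nor
that the varieties have good reduction.

Here is the idea of the proof. We realize $H=\bigotimes H^1(C_i)$, up to a twist,
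as the cohomology of a local system on $\PP^1$ which has large monodromy and
whose fibres near $0$ are successive extensions of Tate twists. We twist it by a
double cover with many pairs of nearby branch points. The cohomology then
acquires a large part of Tate type. The condition that a prescribed deformation
of $H$ be a subquotient is expressed by a set of equations which does not depend
on the number of pairs. Each pair contributes one parameter, and we show that
their first order effects span all the equations. Hensel's lemma finishes the
proof. Killing a fixed obstruction space by many small attachments is
reminiscent of the smoothing of combs \cite{GHS}, and our first order formula is
an analogue of the degeneration formulas of \cite[Chapter III]{Fa}.

\vspace{4mm}
\noindent
{\bf Notation :}
We write $K_0$ for the maximal unramified subfield of $K$ and $v_p$ for the
valuation with $v_p(p)=1$, and we put $\log p=0$. \'Etale cohomology is taken
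over $\overline{K}$. Fontaine's functors are covariant. A hyperelliptic curve is
the smooth projective model of $u^2=g(x)$, with $g$ separable of degree at least
$3$. For topological and Hodge-theoretic arguments we fix an embedding
$\overline{K}\subset\mathbb{C}$.

\section{Preliminary}

In this section we recall how Fontaine's modules vary in families, and we
construct the local system used in the proof.

\subsection{Basic notation}

A {\it pst-space} is a $K$-vector space $M$ together with a finite dimensional
$(\varphi,N,G_K)$-module $M_0$ over $K_0^{\mathrm{nr}}$ and an identification
$M=(M_0\otimes\overline{K})^{G_K}$. No filtration is part of the data.
These form an abelian tensor category, whose morphisms we call {\it pst-linear}.
By \cite{CF}, potentially semi-stable representations are equivalent to weakly
admissible filtered pst-spaces. Subrepresentations correspond to pst-subspaces
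with $t_H=t_N$.

A pst-space is {\it pure of weight $k$} if its Weil--Deligne representation is
pure of weight $k$ in the sense of the weight-monodromy conjecture. This holds
for $H^1$ of a curve and is stable under tensor products. A pst-space is
{\it of Tate type} if $M_0=\Lambda\otimes K_0^{\mathrm{nr}}$ for a graded
$\Qp$-vector space $\Lambda=\bigoplus\Lambda_j$, where $G_K$ acts trivially on
$\Lambda$ and $\varphi=p^j$ on $\Lambda_j$. Then $M=\Lambda_K$, and $N$ is an
endomorphism of $\Lambda$ of degree $-1$. In this case, purity of weight $k$
means that $N$ has the {\it Lefschetz property}: the maps
$N^{2j-k}\colon\Lambda_j\to\Lambda_{k-j}$ are bijective for $2j\ge k$.

\begin{lemma}
\label{pure}
Let $0\to M'\to E\to M\to 0$ be an exact sequence of pst-spaces, where $M$ and
$M'$ are pure of weights $k>k'$.

\noindent
$(1)$ If $k=k'+1$, then the sequence splits uniquely.

\noindent
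$(2)$ If $M$ and $M'$ are of Tate type, then so is $E$.
\end{lemma}

\begin{proof}
Put $P=\Hom(M_0,M_0')^{G_K}$. The groups $\Hom(M,M')$ and
$\mathrm{Ext}^1(M,M')$ are $H^0$ and $H^1$ of the usual complex
$P\to P\oplus P\to P$ formed from $\varphi$ and $N$. The kernel of $N$ on $P$ has
Frobenius weights $\le k'-k<0$, so $H^0=0$. The group $H^2$ is the cokernel of
$p\varphi-1$ on $P/NP$, which has weights $\ge k'-k$. Hence $H^2=0$ if $k=k'+1$.
The Euler characteristic is zero, and (1) follows.

In (2), inertia acts on $E_0$ through a finite unipotent group, hence trivially.
The logarithm of the unipotent part of $\varphi^{[K_0:\Qp]}$ defines a morphism
$M\to M'$, so it vanishes. We conclude by Hilbert's Theorem 90.
\end{proof}

Let $M=\bigoplus M_j$ be a graded vector space and
$\Fil^i_0=\bigoplus_{j\ge i}M_j$. An endomorphism is {\it lowering} if it maps
each $M_i$ into $\bigoplus_{j<i}M_j$. A filtration is {\it opposite} to the
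grading if $M=\Fil^i\oplus\bigoplus_{j<i}M_j$ for all $i$. Such a filtration is
$e^x\Fil_0$ for a unique lowering $x$. If $M$ has a perfect graded pairing for
which the filtration is self-dual, then $x$ is skew, by uniqueness.

\subsection{Variation of pst-spaces}

We use the following facts on Hyodo--Kato cohomology. If $U$ is a smooth
quasi-compact dagger variety over $K$, then $H^i_{\dR}(U)$ is a pst-space,
functorially in $U$ and compatibly with cup products \cite{CN}. If $Z$ is a smooth
algebraic variety, then $H^i_{\dR}(Z)=D_{\dR}(H^i(Z_{\overline{K}},\Qp))$ is a
pst-space \cite{Bei}, and pull-back along a morphism $U\to Z^{\mathrm{an}}$ is
pst-linear \cite{Sha}.

The next proposition is a logarithmic form of the local constancy of Fontaine's
modules (cf.\ \cite{Shi}). The proof follows the pattern of the theorem of the
fixed part. Given a pst-space $\Psi$, commuting morphisms
$N_a\colon\Psi\to\Psi(-1)$ and $\nu=(\nu_a)\in\Qp^m$, we write $\Psi[\nu]$ for
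$\Psi$ with $N$ replaced by $N+\sum\nu_aN_a$.

\begin{proposition}
\label{const}
Let $Z\to Q$ be a smooth projective morphism of smooth $K$-varieties. Let $\cH$
be a subquotient of a Gauss--Manin connection of $Z/Q$, whose fibres at
$K$-points are pst-subquotients. Suppose that, on a small punctured polydisc
$\Delta^*=\{0<|q_a|<\epsilon\}\subset Q^{\mathrm{an}}$, we have
$$
\cH=\Psi\otimes\cO,\qquad \nabla=d+\sum_aN_a\frac{dq_a}{q_a},
$$
with commuting nilpotent $N_a\in\mathrm{End}_K(\Psi)$. Then $\Psi$ has the
structure of a pst-space such that the $N_a\colon\Psi\to\Psi(-1)$ are pst-linear
and, for all $q\in\Delta^*(K)$, the map
$$
\exp\Big(-\sum_a\log(q_a)N_a\Big)\colon\Psi[v_p(q)]\to\cH_q
$$
is an isomorphism of pst-spaces.
\end{proposition}

\begin{proof}
The assertion holds for $H^1_{\dR}$ of the Tate curve
$A_a=\Gm/q_a^{\mathbb{Z}}$ (see \cite{CI}; this fixes our sign convention for
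$N$). Hence it holds for
$\mathcal{T}=\bigotimes_aH^1_{\dR}(A_a)^{\otimes r}$ and for its dual
$\mathcal{T}^\vee=\Pi\otimes\cO$.

Let $B\subset\Delta^*$ be a closed polyannulus with its dagger structure, and let
$Z'\to B$ be the fibre product of $Z$ and the $A_a^r$. Its de Rham Leray spectral
sequence degenerates by \cite{De1}. So the horizontal sections of its $i$-th
Gauss--Manin connection form the quotient of $H^i_{\dR}(Z')$ by the kernel of the
restriction to any one fibre. They thus form a pst-space for which evaluation at
every $K$-point is pst-linear. Gauss--Manin connections are semi-simple
\cite{De2}. By the K\"unneth formula, the space $P$ of horizontal sections of
$\cH\otimes\mathcal{T}$ therefore has the same property. It does not depend on
$B$.

For large $r$, the horizontal map $P\otimes\mathcal{T}^\vee\to\cH$ is surjective.
It is constant in the given trivializations and pst-linear at each $K$-point.
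Its kernel in $P\otimes\Pi$ is stable under the $N_a$, and is therefore a
pst-subspace. We give $\Psi$ the quotient structure.
\end{proof}

\subsection{A local system with fibres of Tate type}

Let $t$ be the coordinate of $\PP^1$ and $\chi$ the quadratic local system
defined by $\sqrt{t}$. We denote by $j$ any open immersion of curves.

\begin{proposition}
\label{pencil}
Let $C_1,\dots,C_n$ be hyperelliptic curves, with $n\ge2$ even, and put $w=n+2$.
If $K$ is large enough, there are a smooth projective variety $X$ of dimension
$w$ and a morphism $F\colon X\to\PP^1$, smooth outside a finite set
$S\ni0,\infty$, with the following properties. Let $\bV$ be the orthogonal
complement of the constant part of $R^{w-1}F_*\Qp$ on $\PP^1\smallsetminus S$.
Put $\bL=\bV\otimes\chi$, and let $\cL$ be its de Rham realization.

\noindent
$(1)$ The geometric monodromy of $\bL$ is Zariski dense in the symplectic group.

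\noindent
$(2)$ $H^1(\PP^1,j_*\bL)\simeq\big(\bigotimes_iH^1(C_i)\big)(-1)$, compatibly
with the pairings up to a scalar.

\noindent
$(3)$ There are an open disc $B\subset\PP^1\smallsetminus S$ with a $K$-point,
a pst-space $\Lambda_K$, and a horizontal trivialization
$\cL|_B=\Lambda_K\otimes\cO$ which is pst-linear at all $K$-points. The space
$\Lambda_K$ is of Tate type and pure of weight $w-1$, with
$\Lambda=\bigoplus_{j=0}^{w-1}\Lambda_j$ and $\dim\Lambda_0\ge2$. At each point of
$B$, the Hodge filtration is opposite to the grading and the Higgs field has the
Lefschetz property.
\end{proposition}

\begin{proof}
\underline{{\bf STEP 1.}}\quad We construct $F$. Write $C_i\colon u^2=g_i(x)$
and $d_i=\deg g_i$. For $b_i\in K$ with $g_i(b_i)\ne0$, consider the rational
function
$$
F=z_1z_2(1-z_1-z_2)\prod_{i=1}^n\frac{g_i(x_i)}{(x_i-b_i)^2}
$$
on $P=(\PP^1)^n\times\PP^2$. Its divisor has simple normal crossings and its
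zeros are simple. Let $U\subset P$ be the complement of the divisor. The critical
points of $F|_U$ are the $c=(c_1,\dots,c_n,\frac13,\frac13)$, where $c_i$ is one
of the $d_i$ roots of
$$
h_i=(x-b_i)g_i'-2g_i.
$$
These roots solve $x-2g_i/g_i'=b_i$, so they are simple for general $b_i$. Since
$\partial\log F(c)/\partial b_i=2/(c_i-b_i)$, the ratio of the values at two
different critical points is a non-constant function of $(b_i)$. We choose the
$b_i$ so that the critical points are non-degenerate and have distinct values.

Blowing up strata repeatedly, we obtain $X\to P$ on which $F$ is a morphism.
We enlarge $K$ so that the strata and the critical points are defined over $K$.
Put $X^\circ=F^{-1}(\Gm)$. A stratum of $X^\circ\smallsetminus U$ is a torus
bundle over a stratum of $P$ which lies on a simple zero of $F$. Hence
\begin{equation}
\label{prim}
F\text{ is a constant multiple of a primitive character on each of these tori.}
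\end{equation}
In particular, $F$ has no critical point in $X^\circ\smallsetminus U$.

Near a point of $P$ on the zero divisor, $F$ is a monomial in local coordinates,
one of which has exponent $1$. Rotation of this coordinate is a circle action
which lifts to $X$ and covers the rotation of $t$. So the monodromy around $0$
acts trivially on the stalks of the direct image to $P$ of the nearby cycles.
It is therefore unipotent on $H^*(X_t)$.

\medskip
\noindent
\underline{{\bf STEP 2.}}\quad We prove (1). The fibres have odd dimension, so the
local monodromy at a critical point $c$ is the symplectic transvection defined by
its vanishing cycle. By semi-simplicity and unipotence at $0$, any direct summand
of $R^iF_*\Qp$ on which all these act trivially is constant. Hence $\bV$ is
spanned by the vanishing cycles. By semi-simplicity again, the local subsystem
$\bV_c$ generated by the vanishing cycle at $c$ is irreducible or zero.

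The relation $\bV_c=\bV_{c'}\ne0$ is preserved when $(g_i,b_i)_i$ moves in the
connected space of complex parameters satisfying the conditions of Step 1.
The monodromy of this space on the critical points is the product of the
symmetric groups $S_{d_i}$. Indeed, for $b_i=0$ and $d=d_i$, the polynomial $h_i$
can be any trinomial $x^d+\alpha x+\beta$. Moreover $h_i=x^d-dx+d-1$ has a double
root, while the corresponding $g_i=x^d/(d-2)+dx-(d-1)/2$ is separable and
non-zero at $0$. For this $g_i$ and general other factors, $F$ has singularities
of type $A_2$ in $U$. For nearby parameters, two vanishing cycles therefore have
intersection number $\pm1$. It follows that $\bV_c=\bV_{c'}\ne0$ whenever $c$ and
$c'$ differ in one coordinate. Thus $\bV$ is irreducible.

Its algebraic monodromy group is generated by unipotent elements, so it is
connected. It contains a transvection, and so it is the full symplectic group by
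\cite[Proposition 6.4]{BH}. The same then holds for $\bL$.

\medskip
\noindent
\underline{{\bf STEP 3.}}\quad We prove (2). The vanishing cycles are non-zero.
Hence, on $\Gm$, the sheaves $R^iF_*\Qp$ are constant apart from the summand
$j_*\bV$. Since $\chi$ has no cohomology on $\Gm$, we get
$H^1(\Gm,j_*\bL)=H^w(X^\circ,F^*\chi)$, and likewise with compact supports.
By \eqref{prim}, we may replace $X^\circ$ by $U$ in both. So
$H^1(\PP^1,j_*\bL)$ is the image of $H^w_c(U,F^*\chi)\to H^w(U,F^*\chi)$.

We apply the K\"unneth formula. The variable $x_i$ contributes $H^1(C_i)$.
In the variables $z_1,z_2$ we have the complement of four general lines, of Euler
characteristic $1$, with monodromy $-1$ around each line. This contributes a
character in degree $2$ whose square is $\Qp(-2)$. It equals $\Qp(-1)$ after
enlarging $K$.

\medskip
\noindent
\underline{{\bf STEP 4.}}\quad We prove (3). Apply Proposition \ref{const} to
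$\bV$ on a small punctured disc $\Delta^*$ around $0$, and let $(\Lambda_K,N_0)$
be the result. With the monodromy filtration $W$ of $N_0$, centred at $w-1$, this
space underlies the limit mixed Hodge structure \cite{St}. We claim that
\begin{equation}
\label{tate}
\gr^W_{2j+1}=0,\quad\text{and }\gr^W_{2j}\text{ is of type }(j,j)
\text{ and is a sum of copies of }K(-j).
\end{equation}

This holds for $H^w(X^\circ)$, because the cohomology of $X$ and of its closed
strata is spanned by algebraic cycles. Let $H'\subset H^w(X^\circ)$ be the kernel
of the restriction to a smooth fibre. It contains $H^1(\Gm,j_*\bV)$, which
surjects onto $H^1(\Delta^*,\bV)$ by Artin's vanishing theorem on $\mathbb{A}^1$.
Hence cup product over an annulus in $\Delta^*$ gives an injection
$$
\ker N_0=H^0(\Delta^*,\bV)\hookrightarrow H'^{\vee}(-w).
$$
In de Rham cohomology it is pst-linear, and it underlies a morphism of mixed Hodge
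structures. By strictness, \eqref{tate} holds for $\ker N_0$. By the Lefschetz
decomposition of $\gr^W$, it holds for $\Lambda_K$.

Thus $\Lambda_K$ is of Tate type, $W_{2j}=\bigoplus_{i\le j}\Lambda_{i,K}$, and the
limit Hodge filtration is opposite to the grading. So is the Hodge filtration at
all $y$ close to $0$. The operator $N_0$ has the Lefschetz property. Hence so does
the Higgs field near $0$, whose residue is $N_0$, and so does $N+v_p(y)N_0$ for all
but finitely many values of $v_p(y)$. We take for $B$ a small disc around a
suitable square $y\in K$, and we replace $N$ by $N+v_p(y)N_0$.

Finally, $\dim\Lambda_0=\dim W_0$ is the $(w-1)$-st Betti number of the dual
complex of $F^{-1}(0)$. This complex and the dual complex of the zero divisor in
$P$ are both deformation retracts of the region $\{\mathrm{ord}\,F>0\}$ in the dual
complex of $P\smallsetminus U$. The dual complex of the zero divisor is the join of
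a circle and of sets of $d_1,\dots,d_n$ points. So
$\dim\Lambda_0=\prod(d_i-1)\ge2$.
\end{proof}

\section{Deformations of Hodge filtrations}

\subsection{Main results}

The filtrations of $D_{\dR}(V)$ which have the same type as the Hodge filtration
are the $K$-points of a flag variety. We give this set the $p$-adic topology.

\begin{theorem}
\label{MT}
Let $C_1,\dots,C_n$ be hyperelliptic curves over $K$ and $V$ a subquotient of
$\bigotimes_iH^1(C_i)$. Every filtration of the pst-space $D_{\dR}(V)$ in a
neighbourhood of the Hodge filtration is weakly admissible and defines a geometric
representation.
\end{theorem}

We deduce this from a polarized statement. {\it From now on we fix data as in
Proposition \ref{pencil}, with $K/\Qp$ Galois.} We put
$$
H=H^1(\PP^1,j_*\bL),\qquad D=D_{\dR}(H).
$$
Then $D$ is pure of weight $w$ and has a perfect symmetric pairing into $K(-w)$.
We fix a splitting $D=\bigoplus D_j$ of its Hodge filtration such that $D_i$ and
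$D_j$ are orthogonal unless $i+j=w$. By Proposition \ref{pencil} (2),
\begin{equation}
\label{range}
D_j=0\quad\text{unless}\quad1\le j\le w-1.
\end{equation}

\begin{theorem}
\label{MT'}
For every sufficiently small skew lowering endomorphism $x'$ of $D$, the filtered
pst-space $(D,e^{x'}\Fil_0)$ corresponds to a subquotient of $H^w(Z,\Qp)$ for some
smooth projective variety $Z$ of dimension $w$ over $K$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{MT}, assuming Theorem \ref{MT'}]
A representation embeds in the induction of its restriction to an open subgroup,
so we may enlarge $K$. Let $A$ be an elliptic curve. Any $V'$ is a direct summand
of $V'\otimes H^1(A)^{\otimes2}(1)$. Replacing $V$ by $V\otimes H^1(A)$ if
necessary, we may therefore assume that $n$ is even.

Put $M=\bigotimes H^1(C_i)$ and write $V=V_1/V_2$. A small deformation of the
filtration of $D_{\dR}(V)$ extends to a small deformation of that of $D_{\dR}(M)$
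which preserves the types of the filtrations induced on $D_{\dR}(V_1)$ and
$D_{\dR}(V_2)$. So we may assume $V=M$.

The $\mathrm{SL}_2$-invariants of $H^1(A)^{\otimes6}(3)$ form a trivial
representation of dimension $5$ with a non-degenerate quadratic form. Over $\Qp$
it contains a hyperbolic plane. Apply Proposition \ref{pencil} to
$C_1,\dots,C_n$ and six copies of $A$. Then $H$ has an orthogonal summand which is
the sum of two dual isotropic copies of $M(-4)$. Any small deformation of the
filtration on one copy extends to a self-dual deformation on $D$, and Theorem
\ref{MT'} applies.
\end{proof}

The rest of this section proves Theorem \ref{MT'}.

\subsection{A degenerating family of double covers}

The group $H^1$ of $\bL$, or of a quadratic twist of it, on an open part of
$\PP^1\smallsetminus S$ is a subspace of $H^w$ of the pull-back of $X$ to the
corresponding double cover. This subspace is cut out by the covering involution,
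by restriction to a fibre, and by cup product with $H^{w-1}(X)$. The same applies
to $\cL$ on a dagger affinoid. Hence these de Rham groups are pst-spaces,
compatibly with restriction and with \'etale cohomology.

Let $\cL^0\to\cL^1$ be Zucker's holomorphic $L^2$-complex \cite{Zu}. It is a
filtered complex of vector bundles on $\PP^1$ which extends the de Rham complex
of $\cL$ and has a filtered pairing into $\Omega^\bullet_{\PP^1}$. It computes $D$
with its Hodge filtration and pairing, and its Hodge spectral sequence
degenerates. In particular, its graded pieces have cohomology only in degree $1$.

For a finite set $Y\subset B(K)$, we put
$$
E_Y=\mathbb{H}^1\big(\cL^0(-Y)\to\cL^1\big),\qquad
E'_Y=\mathbb{H}^1\big(\cL^0\to\cL^1(Y)\big).
$$
These are dual to each other. The space $E'_Y$ consists of the classes on
$\PP^1\smallsetminus(S\cup Y)$ which vanish on small annuli around $S$, so it is a
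pst-space. We give $E_Y$ the dual structure. The sequence
$$
0\to\bigoplus_{y\in Y}\cL_y\to E_Y\to D\to0
$$
is pst-linear and strictly exact. By Lemma \ref{pure}, it has a unique pst-linear
splitting.

The spaces $E_{\{y\}}$ are the fibres of a filtered bundle with connection $\cE$
on $\PP^1\smallsetminus S$. It is the extension of $D\otimes\cO$ by $\cL$ whose
class is the inclusion $D\subset H^1(\PP^1\smallsetminus S,\cL)$. Restriction to
the complement of $B$ and of small discs around $S$ identifies all the
$E'_{\{y\}}$, $y\in B(K)$, horizontally and pst-linearly. So the splittings give a
horizontal trivialization
$$
\cE|_B=(\Lambda_K\oplus D)\otimes\cO.
$$
The Hodge filtration at $y\in B$ is $e^{x_y}\Fil_0$, with a lowering map
$x_y\colon\Lambda_K\oplus D\to\Lambda_K$. Through $e^{x_y}$, the Higgs field along
$\partial/\partial t$ becomes a map $\theta_y\colon\Lambda_K\oplus D\to\Lambda_K$
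of degree $-1$. Up to sign, it sends a class in $\Fil^i\cE_y$, represented near
$y$ by a form $k\,dt$ with $k\in\Fil^{i-1}\cL$, to the image of $k(y)$ in
$\gr^{i-1}\cL_y$.

Now let $Y=\{y_1,\dots,y_m\}$. For $q=(q_1,\dots,q_m)$, we put
$$
R_a=(t-y_a)^2-q_a,\qquad R=\prod_aR_a,\qquad
H_q=H^1\big(\PP^1,j_*(\bL\otimes\sqrt{R})\big).
$$
Let $Q$ be the open set on which $R$ has simple roots outside $S$. For $q\in Q$,
let $Z_q$ be the functorial resolution of the pull-back of $X$ to the projective
curve $u^2=tR(t)$. This pull-back is singular only above $0$ and $\infty$, where it
is \'etale locally independent of $q$. So the $Z_q$ form a smooth projective
family over $Q$, and $H_q$ is a subquotient of $H^w(Z_q,\Qp)$. Let $\cH$ be the
de Rham realization of $(H_q)_q$.

\begin{lemma}
\label{limit}
On a small polydisc around $q=0$, the filtered bundle $\cH$ extends to
$\Psi\otimes\cO$, with $\nabla=d+\sum N_a\,dq_a/q_a$ and a constant pairing.
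Moreover the following hold.

\noindent
$(1)$ There is a strictly exact sequence
$0\to E_Y\to\Psi\to\bigoplus_a\cL_{y_a}(-1)\to0$. The subspace
$\Sigma^-=\bigoplus_a\cL_{y_a}$ of $E_Y$ equals $E_Y^\perp$, and
$\Psi/\Sigma^-=E_Y'$, compatibly with the pairings. The operator $N_a$ is
$\pm\frac12$ times the composite $\Psi\to\cL_{y_a}\subset\Psi$.

\noindent
$(2)$ The maps in $(1)$ are pst-linear for the structure on $\Psi$ given by
Proposition \ref{const}.

\noindent
$(3)$ Let $\alpha$ and $\beta$ be sections of $\Fil^i$ and $\Fil^{i'}$ with
$i+i'\ge w+1$ and $\alpha(0),\beta(0)\in E_Y$. Then, with a fixed sign,
$$
\Big\la\frac{\partial\alpha}{\partial q_a}(0),\beta(0)\Big\ra
=\pm\frac12\big\la\theta_{y_a}\alpha(0),\theta_{y_a}\beta(0)\big\ra,
$$
where on the right we take images in $\gr^i\cE_{y_a}$ and $\gr^{i'}\cE_{y_a}$.
\end{lemma}

\begin{proof}
Zucker's complex for $\bL\otimes\sqrt R$ is
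$$
\cL^0(-m\infty)\cdot R^{1/2}\longrightarrow\cL^1(m\infty)\cdot R^{-1/2}.
$$
This filtered complex and its pairing make sense for all $q$. At $q=0$ it is
$\cL^0(-Y)\to\cL^1(Y)$. Its graded pieces have cohomology only in degree $1$ at
$q=0$, hence also near $0$. So $\mathbb{H}^1$ is a bundle filtered by subbundles.
Its fibre $\Psi$ at $0$ has the filtration and pairing described in (1).

We compute with \v{C}ech cocycles for the covering by small discs around the $y_a$
and the complement of smaller discs. Let $\alpha$ be a section of $\Fil^i$,
represented on the $a$-th disc by $h\,dt/\sqrt{R_a}$ with $h\in\Fil^{i-1}\cL$.
With $s=t-y_a$, we have
$$
\frac{q_ah\,dt}{R_a^{3/2}}
=\frac{s\nabla h}{\sqrt{R_a}}-\nabla\Big(\frac{sh}{\sqrt{R_a}}\Big).
$$
Differentiate the cocycle at fixed $t$. We find that
$\nabla_{q_a\partial/\partial q_a}\alpha$ is represented by $q_a\gamma+\gamma'$,
where $\gamma$ is a cochain in $\Fil^i$. The cochain $\gamma'$ is
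$s\nabla h/(2\sqrt{R_a})$ on the $a$-th disc, $\pm sh/(2\sqrt{R_a})$ on the $a$-th
annulus, and zero elsewhere.

So the connection is logarithmic. At $q=0$, the cochain $\gamma'$ represents
$\pm\frac12h(y_a)\in\cL_{y_a}\subset\Psi$, and $h(y_a)$ is the residue of
$\alpha(0)$ at $y_a$. This gives the formula for $N_a$. The residues are nilpotent,
so the connection has constant coefficients in a unique frame which is the identity
at $0$. This frame converges on a small polydisc. We have proved (1).

Let $O$ be the dagger affinoid obtained by removing small open discs around
$S\cup Y$. For small $q$, the function $\sqrt R/\prod(t-y_a)$ has an analytic branch
on $O$. So the covers $u^2=tR$ and $u^2=t$ are isomorphic over $O$, and we get a
restriction map $\cH\to H^1(O,\cL)\otimes\cO$. It is horizontal, analytic at $q=0$,
and pst-linear at the $K$-points of $Q$. Hence it is the constant map
$\Psi\to E'_Y\subset H^1(O,\cL)$, and this map is pst-linear. Together with duality,
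this proves (2).

In (3), let $\beta$ be represented on the $a$-th disc by $h'dt/\sqrt{R_a}$. The
cochain $\gamma$ pairs to zero with $\beta$ because $i+i'>w$. Taking the residue of
$s\la h,h'\ra dt/(2R_a)$ on the annulus, we obtain
$$
\la\nabla_{q_a\partial/\partial q_a}\alpha,\beta\ra
=\pm\frac14\sum_{s^2=q_a}\la h,h'\ra(y_a+s).
$$
Restrict to the $q_a$-axis. Since $\alpha(0),\beta(0)\in E_Y$, we have
$h=sk+O(q_a)$ and $h'=sk'+O(q_a)$. So the right side is
$\pm\frac12q_a\la k,k'\ra(y_a)+O(q_a^2)$. The left side is
$q_a\la\partial\alpha/\partial q_a,\beta\ra+\la N_a\alpha,\beta\ra$. The last term is
$O(q_a^2)$, since $N_a$ is skew and kills $\alpha(0)$ and $\beta(0)$.
This proves (3).
\end{proof}

We embed $D$ in $E_Y\subset\Psi$ by the unique splitting. Its orthogonal complement
is an extension of $\bigoplus\cL_{y_a}(-1)$ by $\Sigma^-$, so it is of Tate type by
Lemma \ref{pure}. We obtain an orthogonal decomposition of pst-spaces
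\begin{equation}
\label{dec}
\Psi=D\oplus\Sigma_K,\qquad\Sigma=\bigoplus_j\Sigma_j.
\end{equation}
This makes $\Psi$ a graded space. The filtration at $q=0$ is opposite to the
grading, since this holds on $\Sigma^-$, on $D$ and on $\Psi/E_Y$. So the filtration
near $0$ is $e^{x(q)}\Fil_0$, where $x(q)$ is skew, lowering and analytic in $q$.
The operator $x(0)$ preserves $E_Y$ and induces $x_{y_a}$ on its quotient
$\cE_{y_a}$.

\subsection{Equations for a subquotient}

Put $\Gamma=\mathrm{Gal}(K/\Qp)$, $D^\sigma=D\otimes_{K,\sigma}K$ and
$\mathbf{D}=\bigoplus_{\sigma\in\Gamma}D^\sigma$. We fix a homogeneous basis of $D$.
Its conjugates form a basis of $\mathbf{D}$.

\begin{definition}
A {\it configuration} $(\Sigma,N,x)$ consists of
\begin{itemize}
\item a finite dimensional graded $\Qp$-vector space $\Sigma$ with a perfect
symmetric form pairing the degrees $j$ and $w-j$,
\item a skew endomorphism $N$ of $\Sigma$ of degree $-1$, and
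\item a skew lowering endomorphism $x$ of the orthogonal sum $D\oplus\Sigma_K$.
\end{itemize}
It defines the filtered pst-space $(D\oplus\Sigma_K,e^x\Fil_0)$, where $\Sigma_K$ is
of Tate type.
\end{definition}

The conjugate $x^\sigma$ acts on $D^\sigma\oplus\Sigma_K$. We extend the $x^\sigma$
and $N$ by zero to $\mathbf{D}\oplus\Sigma_K$, and we denote by $p_j$ the projection
of this space to $\Sigma_{j,K}$. A {\it word of length $r\ge1$} is an expression
\begin{equation}
\label{word}
\Phi_\pi=\la X_r\,p_{j_{r-1}}X_{r-1}\cdots p_{j_1}X_1v,\ v'\ra.
\end{equation}
Here $v,v'$ are basis vectors of $\mathbf{D}$, each $X_k$ is one of the symbols
$x^\sigma$ or $N$, and
$$
\deg v>j_1>\cdots>j_{r-1}>w-\deg v'.
$$
To exclude trivially zero expressions, we require that $X_1=x^\tau$ and
$X_r=x^{\tau'}$ if $v\in D^\tau$ and $v'\in D^{\tau'}$, and that $N$ occur only
where the degree drops by one.

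The set of words is finite and does not depend on $\Sigma$. Each configuration gives
a vector $\Phi=(\Phi_\pi)_\pi$. The group $\Gamma$ permutes the words, and
$\Phi_{\sigma\pi}=\sigma(\Phi_\pi)$. So these vectors lie in a $\Qp$-form of
$\prod_\pi K$. We denote by $\mathbf{A}$ their $\Qp$-span. If $\pi^\dagger$ is the
reverse of a word $\pi$ of length $r$, then skewness gives
\begin{equation}
\label{rev}
\Phi_{\pi^\dagger}=(-1)^r\Phi_\pi.
\end{equation}

\begin{lemma}
\label{subq}
Suppose that the filtered pst-space of a configuration is weakly admissible and
that all words of length at least $2$ vanish. Let $x'$ be the component of $x$ in
$\mathrm{End}(D)$. Then $(D,e^{x'}\Fil_0)$ is a subquotient of it in the category of
weakly admissible filtered pst-spaces.
\end{lemma}

\begin{proof}
The $K$-span of all the vectors $p_{j_k}X_k\cdots p_{j_1}X_1v$, with $k\ge1$, is
stable under $\Gamma$. So it equals $A_K$ for a graded $N$-stable subspace
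$A\subset\Sigma$. We have $x(D)\subset D\oplus A_K$ by definition, and
$x(A_K)\subset A_K$ by the vanishing of the words. Hence the filtrations induced on
the pst-subspaces $A_K\subset D\oplus A_K$ are $e^x\Fil_0$. Both satisfy $t_H=t_N$,
and the quotient is $(D,e^{x'}\Fil_0)$.
\end{proof}

\subsection{The first order terms}

We recall the formula
$$
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\log(e^xe^{\epsilon\eta})=\delta_x(\eta),
\qquad\delta_x=\frac{\mathrm{ad}\,x}{1-e^{-\mathrm{ad}\,x}}.
$$
Let $x,\theta\colon\Lambda_K\oplus D\to\Lambda_K$ be skew on $\Lambda_K$, with $x$
lowering and $\theta$ of degree $-1$. Let $\Sigma=\Lambda\oplus\Lambda^\vee$ be the
hyperbolic space, graded so that degrees $j$ and $w-j$ are paired. We extend $N$ and
$x$ to skew operators with zero component from $\Lambda^\vee$ to $\Lambda$. We define
a skew operator $\eta$ of degree $-1$ by $\eta(\Lambda^\vee)=0$ and
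$$
\la\eta a,b\ra=\la\theta a,\theta b\ra\qquad(a,b\in\Lambda_K\oplus D).
$$
On the right, the pairing is the symplectic form of $\Lambda$.

For $\sigma\in\Gamma$, let $\Phi'_\sigma$ be the derivative of $\Phi$ with respect to
$x^\sigma$ in the direction $\delta_{x^\sigma}(\eta^\sigma)$. By adjointness, each of
its coordinates is a linear combination of terms
\begin{equation}
\label{term}
\la\eta^\sigma uv,\ u'v'\ra,
\end{equation}
where $u,u'$ are monomials in the $x^\tau$, $N$ and the $p_j$. We regard
$\Phi'_\sigma$ as a polynomial in independent variables
$(x^\tau,\theta^\tau)_{\tau\in\Gamma}$. For $y\in B(K)$, we write $\Phi'_\sigma(y)$
for its value at the conjugates of $(x_y,\theta_y)$. Then
$$
\Theta_y\colon K\to\mathbf{A},\qquad q\mapsto\sum_\sigma\sigma(q)\Phi'_\sigma(y)
$$
is a $\Qp$-linear map. It has values in $\mathbf{A}$ because it is the derivative of
$\Phi$ along a family of configurations.

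\begin{proposition}
\label{span}
The images of the maps $\Theta_y$ span $\mathbf{A}$, even if finitely many points
$y\in B(K)$ are omitted.
\end{proposition}

\begin{proof}
Let $\lambda=\sum c_\pi\Phi_\pi$, with $c_\pi\in K$, be a linear form which kills these
images. It then kills all the corresponding $\Phi'_\sigma(y)$. By \eqref{rev}, we may
assume $c_{\pi^\dagger}=(-1)^rc_\pi$ without changing $\lambda|_{\mathbf{A}}$. We show
that all $c_\pi$ vanish. We extend scalars to $\overline{K}$.

\medskip
\noindent
\underline{{\bf STEP 1.}}\quad We replace the periods by free variables.
Put $\mathcal{G}=\Sp(\Lambda)\ltimes\Hom(D,\Lambda)$. The algebraic monodromy group of
$\cE$ is a subgroup of $\mathcal{G}$ which surjects onto $\Sp(\Lambda)$. It meets
$\Hom(D,\Lambda)$ in $\Hom(D/D',\Lambda)$ for some subspace $D'\subset D$. The part of
$\cE$ above $D'$ has reductive monodromy, so it splits. Since $D$ injects into
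$H^1(\PP^1\smallsetminus S,\cL)$, we get $D'=0$. As $\cE$ has regular singularities,
its differential Galois group is $\mathcal{G}$.

Consider the algebraic $\mathcal{G}$-torsor of isomorphisms
$\cE_t\simeq\Lambda\oplus D$ which are symplectic on $\cL_t$ and induce the identity on
$D$. By the above, the horizontal trivialization over $B$ is Zariski dense in it. The
pair $(x,\theta)$ is a regular function on the open subset where the filtration is
opposite to the grading. Looking at the fibre over one point $y_0\in B(K)$, we see that
the Zariski closure of $\{(x_y,\theta_y)\}_{y\in B}$ contains all pairs
\begin{equation}
\label{free}
(x,\ g\theta_{y_0}g^{-1}),\qquad x\in\mathrm{Lie}\,\mathcal{G}\text{ lowering},\quad
g\in\mathcal{G}\text{ of degree }0.
\end{equation}
The same holds for each conjugate. An analytic function on $\prod_\tau\tau(B)$ which
vanishes at $(\tau y)_\tau$, for all $y$ in a non-empty open subset of $B(K)$, is zero.
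Hence $\lambda(\Phi'_\sigma)=0$ whenever the $(x^\tau,\theta^\tau)$ are chosen
independently as in \eqref{free}.

\medskip
\noindent
\underline{{\bf STEP 2.}}\quad We specialize these variables.
Since $N$ has the Lefschetz property and $\dim\Lambda_0\ge2$, there are two graded,
$N$-stable, isotropic subspaces $\Lambda',\Lambda''\subset\Lambda$ which are dual to
each other and have dimension one in each degree $0,\dots,w-1$. Choose a homogeneous
basis $e_j$ of $\Lambda'$ with $Ne_j=e_{j-1}$. The group $\mathrm{GL}(\Lambda')$ embeds
in $\Sp(\Lambda)$.

Both $N$ and $\theta^\sigma_{y_0}|_\Lambda$ have the Lefschetz property. They therefore
belong to $\mathfrak{sl}_2$-triples with the same semi-simple element, and are conjugate
under the degree $0$ part of $\Sp(\Lambda)$. So in \eqref{free} we may take
$$
\theta^\sigma=\theta_1\zeta+\theta_2.
$$
Here $\theta_1=lNl^{-1}$ with $l\in\mathrm{GL}(\Lambda')$ any diagonal matrix. The map
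$\zeta$ is the identity on $\Lambda$, and on $D^\sigma$ it is any map
$z\colon D^\sigma\to\Lambda'\oplus\Lambda''$ of degree $0$. The map
$\theta_2\colon D^\sigma\to\Lambda$ does not depend on $z$. For each $\tau$, we take
$x^\tau|_\Lambda\in\mathfrak{gl}(\Lambda')$ and
$x^\tau(D^\tau)\subset\Lambda'\oplus\Lambda''$, and otherwise arbitrary.

A term \eqref{term} has degree at most $2$ in $z$ and the $x^\tau|_{D^\tau}$ together.
Its part of degree $2$ is obtained by omitting $\theta_2$. So we may omit $\theta_2$.
Let $\zeta',\zeta''$ be the components of $\zeta$ in $\Lambda',\Lambda''$. On the
vectors occurring in \eqref{term}, we then have $\eta^\sigma=\eta'-\eta'^*$, where
$$
\la\eta'a,b\ra=-\la\theta_1^2\zeta'a,\zeta''b\ra.
$$
Let $A_\pi(\eta')$ be the derivative of $\Phi_\pi$ computed with $\eta'$ in place of
$\eta^\sigma$. Taking adjoints gives $A_\pi(-\eta'^*)=(-1)^rA_{\pi^\dagger}(\eta')$.
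By the symmetry of the $c_\pi$, we obtain
\begin{equation}
\label{half}
\sum_\pi c_\pi A_\pi(\eta')=0.
\end{equation}

This equation is linear in $\eta'$. The coefficients of $\theta_1^2e_j$, for
$2\le j\le w-1$, are distinct characters of $l$, and $z$ is arbitrary. Hence
\eqref{half} holds when $\eta'$ is given by any bilinear form on
\begin{equation}
\label{forms}
(\Lambda'\oplus D^\sigma)_j\times(\Lambda''\oplus D^\sigma)_{w+1-j},
\qquad2\le j\le w-1,
\end{equation}
extended by zero on the other components.

\medskip
\noindent
\underline{{\bf STEP 3.}}\quad Fix basis vectors $v\in D^\tau$ and $v'\in D^{\tau'}$.
Put $a=\deg v$ and $b=w-\deg v'$, and assume $a>b$. By \eqref{range}, we have
$1\le b<a\le w-1$. Consider a space with basis $\epsilon_b,\dots,\epsilon_a$. For
$\sigma\in\Gamma$, let $I^\sigma$ be spanned by the $\epsilon_i$ with $b<i<a$, together
with $\epsilon_a$ if $\sigma=\tau$ and with $\epsilon_b$ if $\sigma=\tau'$. Let
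$U^\sigma$ be the group of the $e^{\xi^\sigma}$, where $\xi^\sigma$ is a lowering
endomorphism of $I^\sigma$.

A word from $v$ to $v'$ is a descending path from $a$ to $b$. We attach to it the
product of the matrix entries of the $\xi^\sigma$ along its steps $x^\sigma$, with the
factor $1$ for each step $N$. Different words give different non-constant monomials.
Let $f$ be the sum of these monomials with coefficients $c_\pi$. It is a function on
$\prod_\sigma U^\sigma$, and it suffices to show that it is constant.

Fix $\sigma$ and $j$ with $\epsilon_j,\epsilon_{j-1}\in I^\sigma$. Let $\partial$ be the
left invariant vector field on $U^\sigma$ given by the elementary matrix
$\epsilon_j\mapsto\epsilon_{j-1}$. Each monomial of $\partial f$ comes from a descending
path from $a$ to $b$ by omitting the step from $j$ to $j-1$. So $\partial f$ involves only
the entries between indices $\ge j$ and the entries between indices $\le j-1$.

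We realize these entries in Step 2. Identify $\epsilon_a$ with $v$, and $\epsilon_i$ with
$e_i\in\Lambda'$ for $j\le i<a$. Identify $\epsilon_b$ with the vector dual to $v'$. For
$b<i<j$, identify $\epsilon_i$ with the vector of $(\Lambda'')^\vee$ corresponding to
$e_{i-1}$ under the symplectic form. The entries leaving $\epsilon_a$ are then coordinates
of $x^\tau(v)$ in $\Lambda'$. Those entering $\epsilon_b$ are, up to sign, coordinates of
$x^{\tau'}(v')$ in $\Lambda''$. The remaining ones are entries of the operators on
$\Lambda'$, between indices $\ge j$ in the first group and between indices $\le j-2$ in the
second. So all of them can be prescribed independently.

We set the other entries equal to zero, and we take for $\eta'$ the elementary matrix
$\epsilon_j\mapsto\epsilon_{j-1}$. This is allowed by \eqref{forms}. Only words from $v$ to
$v'$ contribute to \eqref{half}, and their sum is $\partial f$. Thus $\partial f=0$. These
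vector fields generate the Lie algebra of $\prod U^\sigma$, so $f$ is constant.
\end{proof}

\subsection{Proof of Theorem \ref{MT'}}

By Proposition \ref{span}, we can choose $Y=\{y_1,\dots,y_m\}$ as the disjoint union of two
sets, for each of which the images of the $\Theta_y$ span $\mathbf{A}$. Then
$$
\Theta\colon K^m\to\mathbf{A},\qquad q\mapsto\sum_a\Theta_{y_a}(q_a)
$$
is surjective, and its kernel is not contained in any of the subspaces $\{q_a=0\}$. Hence
$\Theta(c)=0$ for some $c\in(K^\times)^m$.

We use the decomposition \eqref{dec}. Each $N_a$ kills $D$ and, being pst-linear, comes from
an endomorphism of $\Sigma$ of degree $-1$. For small $q\in K^m$, and for $\ell\in K^m$ and
$\nu\in\Qp^m$, let $\Phi(q,\ell,\nu)\in\mathbf{A}$ be the vector attached to the configuration
$$
\Big(\Sigma,\ \ N+\sum_a\nu_aN_a,\ \ \log\big(e^{\sum\ell_aN_a}\,e^{x(q)}\big)\Big).
$$
It is a convergent power series in the conjugates of $q$, and a polynomial in $\nu$ and the
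conjugates of $\ell$. If all $q_a$ are non-zero, $\ell=\log q$ and $\nu=v_p(q)$, then this
configuration defines $D_{\dR}(H_q)$, by Proposition \ref{const}.

At $q=0$, all the operators map $D\oplus\Sigma^-$ into $\Sigma^-$, which is orthogonal to $D$.
So $\Phi(0,\ell,\nu)=0$. Put
$$
\eta_a=e^{-x(0)}\,\frac{\partial e^{x(q)}}{\partial q_a}\Big|_{q=0}.
$$
Let $\alpha_0,\beta_0\in E_Y$ be homogeneous of degrees $i,i'$. We claim that
$$
\la\eta_a\alpha_0,\beta_0\ra=\pm\tfrac12\la\theta_{y_a}\alpha_0,\theta_{y_a}\beta_0\ra.
$$
If $i+i'\le w$, both sides vanish for reasons of degree. Otherwise this is Lemma \ref{limit} (3)
for the sections $e^{x(q)}\alpha_0$ and $e^{x(q)}\beta_0$.

The derivative of a word at $q=0$ is a sum of terms as in \eqref{term}. These depend only on the
above form on $E_Y$ and on the restrictions of the operators to $E_Y$. As the $N_a$ vanish on
$E_Y$, we conclude that
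\begin{equation}
\label{exp}
\Phi(q,\ell,\nu)=\pm\tfrac12\Theta(q)+(\text{terms of order at least $2$ in }q).
\end{equation}

For an integer $M>0$ and $z\in(p^2\cO_K)^m$, put $q_a=p^Mc_a(1+z_a)$. Then
$\log q_a=\log c_a+\log(1+z_a)$ does not depend on $M$. The number $v_p(q_a)=M+v_p(c_a)$ does not
depend on $z$ and stays $p$-adically bounded. By \eqref{exp} and $\Theta(c)=0$, we have
$$
p^{-M}\Phi(q,\log q,v_p(q))=\pm\tfrac12\Theta(c_1z_1,\dots,c_mz_m)+p^M\rho_M(z).
$$
Here $\rho_M$ is an $\mathbf{A}$-valued power series in $\mathbb{Z}_p$-coordinates on
$(p^2\cO_K)^m$, whose Gauss norm is bounded as $M\to\infty$. The linear term is surjective over
$\Qp$. By Hensel's lemma, for large $M$ the image of this map contains a neighbourhood of $0$ in
$\mathbf{A}$. We fix such an $M$.

Now let $x'$ be a small skew lowering endomorphism of $D$. The vector attached to the configuration
$(0,0,x')$ is a small element of $\mathbf{A}$. So it equals $\Phi(q,\log q,v_p(q))$ for some $q$ as
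above. For this $q$, the words of length at least $2$ vanish, and the words of length $1$ show that
the component in $\mathrm{End}(D)$ is $x'$. By Lemma \ref{subq}, $(D,e^{x'}\Fil_0)$ corresponds to a
subquotient of $H_q$, and hence of $H^w(Z_q,\Qp)$. \qed

\section{Period domains and monodromy groups}

\subsection{Statements}

Let $G$ be a connected reductive group over $\Qp$, $\mu$ a cocharacter defined over $K$, and
$b\in G(K_0)$. Let $\cF$ be the variety of filtrations of type $\mu$. For a finite extension $K'/K$, a
point of $\cF(K')$ attaches a filtered $\varphi$-module to each representation of $G$ \cite{RZ}. We
call the point {\it geometric} if all of these are weakly admissible and define geometric
representations of $G_{K'}$. Geometric representations are stable under direct sums, tensor products,
duals and subquotients. So it suffices to check this for one faithful representation of $G$.

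\begin{theorem}
\label{PD}
Let $T\subset G$ be a torus which splits over an unramified extension, and let $\mu\in X_*(T)$. There
exist $K$ and $b\in T(K_0)$, whose Newton point is the average of the Galois conjugates of $\mu$, with
the following property. For every finite extension $K'/K$, the point defined by $\mu$ has a
neighbourhood in $\cF(K')$ which consists of geometric points.
\end{theorem}

\begin{remark}
\label{cases}
(1) If $G$ splits over an unramified extension, it has an elliptic maximal torus $T$ with the same
property \cite{DB}. Every conjugacy class of cocharacters meets $X_*(T)$. The Galois average of such a
cocharacter is central, so $b$ is basic.

\noindent
(2) Let $G_0$ be split, with split maximal torus $T_0$, and let $\mu_0\in X_*(T_0)$. A rational
cocharacter $\nu$ satisfies Mazur's inequality if it lies in the convex hull of the Weyl orbit of
$\mu_0$. It is then the average of some $f$ elements $\mu_1,\dots,\mu_f$ of this orbit, with repetitions
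allowed. Let $E/\Qp$ be unramified of degree $f$, and apply the theorem to
$\mathrm{Res}_{E/\Qp}T_0\subset\mathrm{Res}_{E/\Qp}G_0$ and $(\mu_1,\dots,\mu_f)$. We obtain an open set
of geometric points with coefficients in $E$, with Hodge type $\mu_0$ at every embedding and with Newton
point $\nu$.
\end{remark}

\begin{corollary}
\label{mono}
Let $G$ be split, simple and adjoint, let $\mu\ne1$, and let $b$ be as in Remark \ref{cases} $(1)$. If
$[K':\Qp]$ is large enough, then all points of the above neighbourhood outside a meagre subset have
algebraic monodromy group $G$ over $\overline{\mathbb{Q}}_p$.
\end{corollary}

\subsection{Proofs of Theorem \ref{PD} and Corollary \ref{mono}}

\begin{proof}[Proof of Theorem \ref{PD}]
Choose a multiple $f$ of $3$ such that the unramified extension $E/\Qp$ of degree $f$ splits $T$. Put
$d=p^f-1$, and let $C$ be the curve $u^2=x^d-1$. Its Jacobian has complex multiplication, so $H^1(C)$ is
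crystalline over some $K\supset E$.

Under the $d$-th roots of unity, $H^1(C)\otimes E$ is the sum of lines indexed by the
$a\in\mathbb{Z}/d\mathbb{Z}$ with $2a\ne0$. The holomorphic forms are the $x^{a-1}dx/u$ with $0<a<d/2$.
Exactly one of the $f$ classes $-(p-1)p^j$, $0\le j<f$, lies in this range, namely the one with $j=f-1$.
So $H^1(C)$ has a direct summand $\psi$ which is a character $G_K\to E^\times$, with Hodge degree $1$ at
one embedding of $E$ and $0$ at the others.

The quotient curve $u^2=x^{p^3-1}-1$ similarly gives a summand $\psi_3$ of dimension $3$. The character
$(\det\psi_3)(1)$ is crystalline of Hodge degree $0$. Hence
$$
\psi_0=\psi\otimes\big((\det\psi_3)(1)\big)^{-1}
$$
has the same Hodge degrees as $\psi$. It is a direct summand of the self-dual semi-simple representation
$W=H^1(C)^{\otimes4}(2)$, which also contains at least two copies of the trivial representation.

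Let $\mathrm{Res}_{E/\Qp}\Gm\to T$ be the homomorphism which sends the Hodge cocharacter of $\psi_0$ to
$\mu$. Its composite with $\psi_0$ is a crystalline homomorphism $\rho\colon G_K\to T(\Qp)$. As $T$ splits
over $K_0$, the associated filtered isocrystal with $T$-structure is given by $\mu$ and some
$b\in T(K_0)$. By weak admissibility, the Newton point of $b$ is the Galois average of $\mu$.

Let $r$ be a faithful representation of $G$. Over $E$, the representation $r\circ\rho$ is a sum of
monomials in the conjugates of $\psi_0^{\pm1}$. Each such monomial occurs in $W^{\otimes k}$ with a
multiplicity that tends to infinity with $k$. So $r\circ\rho$ is a direct summand of
$H^1(C)^{\otimes4k}(2k)$ for large $k$. Theorem \ref{MT}, applied over $K'$, gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mono}]
Put $d=[K':\Qp]$. We work over $\overline{\mathbb{Q}}_p$, with the fibre functor given by
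$D_{\mathrm{cris}}$ and one embedding of $K'_0$. The monodromy group of a point $x$ is then a subgroup
$G_x\subset G$. For each embedding $\sigma$ of $K'$, a power of Frobenius transports $\sigma(x)$ to a
filtration $x_\sigma=g_\sigma\sigma(x)$ of this fibre functor. Here $g_\sigma\in G$ is independent of $x$,
and $x_\sigma$ is defined by a cocharacter of $G_x$. Suppose that $G_x\ne G$. By the theorem of Borel and
Tits, either $G_x^\circ$ is reductive or $G_x$ lies in a proper parabolic subgroup $P$.

In the first case, the $x_\sigma$ lie in a finite union of closed $G_x^\circ$-orbits which depends only on
$G_x^\circ$. None of these orbits is $\cF$. Otherwise $\mathrm{Lie}\,G_x$ would contain all negative weight
spaces of a conjugate of $\mu$ lying in $G_x$. Being reductive, it would contain the positive ones too, and
together these generate $\mathrm{Lie}\,G$.

In the second case, $\mathrm{Lie}\,P$ defines a subrepresentation of the adjoint representation, whose
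isocrystal has slope $0$. So the degrees of the filtrations $x_\sigma$ on $\mathrm{Lie}\,P$ add up to zero.
These degrees lie in a fixed finite set, and the degree is negative on the open $P$-orbit of $\cF$. Hence at
least $\kappa d$ of the $x_\sigma$ lie outside this orbit, for a constant $\kappa>0$ depending only on
$(G,\mu)$.

There are countably many conjugacy classes of connected reductive subgroups and of parabolic subgroups. So, if
$\min(1,\kappa)d>\dim G$, the tuple $(x_\sigma)_\sigma$ lies in a fixed countable union of proper closed
subvarieties of $\cF^d$. Every non-empty open subset of $\cF(K')$ has Zariski dense image in $\cF^d$. Hence
the inverse image of each of these subvarieties is nowhere dense, as desired.
\end{proof}

\end{document}
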